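\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem*{Claim}{Statement (S)}
\newtheorem*{Prob}{Problem}
\theoremstyle{definition}
\newtheorem{Rem}[Thm]{Remark}

\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\id}{id}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cm}{\mathcal{M}}
\newcommand{\inp}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\lmin}{\lambda_{min}^+}
\newcommand{\pa}{\partial}
\newcommand{\ga}{\gamma}
\newcommand{\al}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\vr}{\varepsilon}
\newcommand{\La}{\Lambda}

\begin{document}

\title{On the B\"ar-Hijazi-Lott invariant: a counterexample to the strict
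inequality and a corrected criterion}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sire and Xu stated that the B\"ar-Hijazi-Lott invariant of a closed spin
manifold of dimension $m\geq6$ is strictly smaller than that of the round
sphere whenever the metric is not locally conformally flat. We show that this
statement is false for every $m\geq6$, so it cannot be proved as stated. There
is an open set of metrics on $S^m$, with nowhere vanishing Weyl tensor, whose
invariant equals the spherical value and is not attained. We also give a short
proof of the strict inequality under an algebraic condition on the Weyl tensor
at one point.

\medskip
\noindent\textbf{Keywords.} Dirac operator; spinorial Yamabe equation; Weyl
tensor; non-existence of minimizers.
\end{abstract}

\section{Introduction}

On a closed manifold of dimension $m\geq6$, a single point at which the Weyl
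tensor is non-zero forces the Yamabe constant below that of the sphere. This
theorem of Aubin \cite{Aubin} is a main step in the solution of the Yamabe
problem (see \cite{LP}). The Dirac operator is also conformally covariant, and
one may ask whether it obeys the same principle.

Let $(M,g,\sigma)$ be a closed spin manifold of dimension $m$, and let
$\lambda_1^+(g)$ be the first positive eigenvalue of its Dirac operator $D_g$.
The \emph{B\"ar-Hijazi-Lott invariant} \cite{Bar,Hijazi,Lott} is
\[
\lmin(M,g,\sigma)=\inf_{\tilde g\in[g]}\lambda_1^+(\tilde g)\Vol(M,\tilde g)^{1/m}.
\]
For the unit round sphere $(S^m,g_0)$, of volume $\omega_m$, it equals
$\La:=\frac m2\omega_m^{1/m}$. Put $2^*=\frac{2m}{m-1}$ and $q=\frac{2m}{m+1}$,
and write $(\cdot,\cdot)$ for the real part of the Hermitian product of
spinors. The associated equation is
\begin{equation}\label{SY}
D_g\psi=|\psi|^{2^*-2}\psi .
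\end{equation}
We shall use the following results of Ammann \cite{Am03,Am09} (see also
\cite{AGHM}). They hold whether or not $D_g$ is invertible.
\begin{itemize}
\item[(A1)] $0<\lmin(M,g,\sigma)\leq\La$.
\item[(A2)] $\lmin(M,g,\sigma)$ is the infimum, over smooth spinors with
positive denominator, of the conformally invariant quotient
\[
J(\psi)=\frac{\big(\int_M|D_g\psi|^q\,d\vol_g\big)^{2/q}}{\int_M(D_g\psi,\psi)\,d\vol_g}.
\]
\item[(A3)] If $\lmin(M,g,\sigma)<\La$, then \eqref{SY} has a $C^1$ solution
with $\int_M|\psi|^{2^*}d\vol_g=\lmin(M,g,\sigma)^m$.
\end{itemize}
These facts motivate the following question.

\begin{Prob}
Is $\lmin(M,g,\sigma)<\La$ whenever $(M,g)$ is not conformal to the round sphere?
\end{Prob}

Ammann, Humbert and Morel \cite{AHM} obtained the strict inequality from a
condition on the mass endomorphism at a point near which $g$ is conformally
flat. Isobe and Xu \cite{IX} obtained it for certain perturbations of the round
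metric. The main theorem of Sire and Xu \cite[Theorem 1.1]{SX} is the
following assertion.

\begin{Claim}
If $m\geq6$ and $(M,g)$ is not locally conformally flat, then \eqref{SY} has a
solution with $0<\int_M|\psi|^{2^*}d\vol_g<\La^m$, and $\lmin(M,g,\sigma)<\La$.
\end{Claim}

Wei and Xu \cite{WX} have recently acknowledged a gap in its proof. They
observe that the leading correction to the energy of a bubble consists of a
metric term and a Clifford four-form term, and that the first one can raise the
energy when the second one vanishes. They list the Problem as open, and they
leave open whether another test spinor would give the strict inequality for
their example.

We do not prove (S). Our main result is that both of its conclusions are false.
On $S^m\subset\R^{m+1}$ let
\[
u(z)=z_1^2+z_2^2+z_3^2,\qquad \kappa_*=du\otimes du .
\]

\begin{Thm}\label{main}
Let $m\geq6$. There are $t_0>0$ and a $C^\infty$-open neighborhood $\mathcal V$
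of $\kappa_*$, in the space of symmetric $2$-tensors on $S^m$, such that every
metric $g=g_0+t\kappa$ with $0<t<t_0$ and $\kappa\in\mathcal V$ has the
following properties.
\begin{itemize}
\item[$(1)$] The Weyl tensor of $g$ vanishes nowhere.
\item[$(2)$] Every non-trivial solution $\psi\in H^{1/2}$ of \eqref{SY}
satisfies $\int_{S^m}|\psi|^{2^*}d\vol_g>\La^m$.
\item[$(3)$] $\lmin(S^m,g,\sigma)=\La$, and no metric in $[g]$ attains this value.
\end{itemize}
\end{Thm}

These metrics form a non-empty open set, so we also obtain:

\begin{Cor}
In every dimension $m\geq6$ the Problem has a negative answer, and both
Statement {\rm(S)} and the density assertion \cite[Corollary 1.2]{SX} are false.
\end{Cor}

The conclusions of (S) do hold under a stronger hypothesis. In an orthonormal
basis $(e_i)$ of $T_pM$, put
\[
|W|^2=\sum_{i,j,\al,\bt}W_{ij\al\bt}^2,\qquad
\mathcal W_{\al\bt}\Psi=\sum_{i,j}W_{ij\al\bt}\,e_i\cdot e_j\cdot\Psi .
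\]

\begin{Thm}\label{positive}
Let $(M,g,\sigma)$ be a closed spin manifold of dimension $m\geq6$. Suppose
that at some point $p$ there is a spinor $\Psi$ with
\begin{equation}\label{criterion}
\sum_{\al,\bt}|\mathcal W_{\al\bt}\Psi|^2<\frac43\,|W|^2|\Psi|^2 .
\end{equation}
Then $\lmin(M,g,\sigma)<\La$, and \eqref{SY} has a solution with
$0<\int_M|\psi|^{2^*}d\vol_g<\La^m$.
\end{Thm}

For example, \eqref{criterion} holds on every non-flat manifold with a non-zero
parallel spinor, since that spinor makes the left-hand side vanish.
Theorem \ref{positive} is a general pointwise form of the competition between
the two terms observed in \cite{WX}, and we claim no novelty for that
mechanism. Its proof is a direct evaluation of $J$. It needs neither the
reduction theory of \cite[Section 2]{SX} nor a separate treatment of $\ker D_g$.

\begin{Rem}
The sign error in \cite{SX} occurs in the proof of Lemma 4.6 there. The
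derivative $(g^{ij}R_{i\al j\bt})_{,kl}$ is expanded with a contribution from
the second derivatives of $g^{ij}$, although covariant differentiation commutes
with contraction. Without that contribution, the coefficient of the term called
$J_6$ is $+\frac1{72}$ instead of $-\frac1{360}$ (for $\tau=0$). This agrees
with Lemma \ref{lem:Dirac} below, which does not involve derivatives of the
curvature.
\end{Rem}

To prove Theorem \ref{main} we have to exclude all solutions of low energy, and
not only one family of test spinors. Such a solution is close to a bubble. We
choose coordinates, depending on the bubble, in which the leading part $k$ of
the perturbation of the metric is transverse and trace-free. The bubble then
solves the equation to first order. To second order its energy changes by a
positive multiple of $\int|k|^2$, taken in the round metric of the bubble, plus
the action of a differential form on its spinor parameter. The tensor
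$\kappa_*$ is chosen so that every bubble is centered at a fixed point of $m-1$
commuting reflections preserving $\kappa_*$, and these force the form to vanish.

The perturbation framework goes back to Isobe \cite{Is13} and Isobe and Xu
\cite{IX}. Writing the metric as $e^h$ with $h$ trace-free is familiar from
Brendle \cite{Brendle}. Analogous non-attainment results near the round sphere
were proved by Cheng, Malchiodi and Yang \cite{CMY} for the CR Sobolev quotient,
and by Premoselli and V\'etois \cite{PV} for the second conformal eigenvalue.

Section \ref{sec:an} gives a necessary condition for the existence of
low-energy solutions. Section \ref{sec:geo} contains the geometric formulas,
and Section \ref{sec:proof} proves the two theorems. Throughout, $m\geq6$ and
repeated indices are summed.

\section{Analytical preliminaries}\label{sec:an}

\subsection{Functional settings}

Let $\ga_1,\dots,\ga_m$ be the skew-Hermitian Clifford matrices on the spinor
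module $\mathbb S_m$, with $\ga_i\ga_j+\ga_j\ga_i=-2\delta_{ij}$. We identify
$x\in\R^m$ with $x_i\ga_i$, and we set $D=\ga_i\pa_i$ and
$\inp{\psi}{\chi}=\int_{\R^m}(\psi,\chi)\,dx$.

Let $X$ be the completion of $C_c^\infty(\R^m,\mathbb S_m)$ in the norm
$\|\psi\|=\|D\psi\|_q$. The boundedness of the Riesz transforms and the
inequalities of Sobolev and Hardy give
\begin{equation}\label{Hardy}
\|\pa\psi\|_q+\|\psi\|_{2^*}+\big\|\psi/|x|\big\|_q\leq C\|\psi\| .
\end{equation}
The exponents $q$ and $2^*$ are conjugate, and $N(\psi)=|\psi|^{2^*-2}\psi$
defines a $C^1$ map from $L^{2^*}$ to $L^q$.

Put $\rho=(1+|x|^2)^{-1}$. For $|\Psi|=m^{(m-1)/2}$, $y\in\R^m$ and $\lambda>0$, set
\[
U_\Psi=\rho^{m/2}(1-x)\Psi,\qquad
\phi_{y,\lambda,\Psi}(x)=\lambda^{-\frac{m-1}2}U_\Psi\Big(\frac{x-y}\lambda\Big).
\]
We call the spinors $\phi_{y,\lambda,\Psi}$ \emph{bubbles} and denote their set
by $\cm\subset X$. Writing $U=U_\Psi$, we have
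\begin{equation}\label{dU}
\pa_jU=-m\rho x_jU-\rho^{m/2}\ga_j\Psi,\qquad DU=m\rho U=N(U).
\end{equation}
The measure
\[
\nu_{y,\lambda}:=|\phi_{y,\lambda,\Psi}|^{2^*}dx
=\Big(\frac{m\lambda}{\lambda^2+|x-y|^2}\Big)^mdx
\]
has total mass $\La^m$. We need two further published results.
\begin{itemize}
\item[(B1)] A non-zero solution $\psi\in X$ of $D\psi=N(\psi)$ satisfies
$\int|\psi|^{2^*}\geq\La^m$, with equality only if $\psi\in\cm$
(see \cite{Am09,Is11} and \cite{BMW}).
\item[(B2)] If a bounded sequence in $X$ does not tend to $0$ in $L^{2^*}$,
then, after suitable translations and norm-preserving dilations, a subsequence
has a non-zero weak limit \cite{Solimini}.
\end{itemize}
The next lemma is known \cite{Is13,WZ}. We include a short proof.

\begin{Lem}\label{lem:nondeg}
$\cm$ is a submanifold of $X$. For $\phi\in\cm$, the kernel of
$L_\phi=D-N'(\phi):X\to L^q$ is $T_\phi\cm$.
\end{Lem}

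\begin{proof}
Let $d=\dim_\R\mathbb S_m$. The parametrization of $\cm$ is an embedding,
because $|\phi|$ determines $(y,\lambda)$, also infinitesimally, and $\phi$ is
linear in $\Psi$. So $\dim\cm=(m+1)+(d-1)$, and clearly
$T_\phi\cm\subset\ker L_\phi$.

By conformal covariance we may work on $S^m$ with $\phi=(m/2)^{(m-1)/2}\zeta$,
where $|\zeta|=1$ and $\nabla_v\zeta=-\frac12v\cdot\zeta$. An element $w$ of
the kernel is smooth and satisfies
\[
Dw=\tfrac m2w+cf\zeta,\qquad f=(w,\zeta),\quad c=\tfrac m{m-1}.
\]
Hence $(D^2w,\zeta)=(\frac{m^2}4+mc)f$. From
$D^2=\nabla^*\nabla+\frac{m(m-1)}4$ we get
$(\nabla^*\nabla w,\zeta)=(\frac m4+mc)f$. Moreover
$\nabla^*\nabla\zeta=\frac m4\zeta$ and
$2(\nabla w,\nabla\zeta)=(Dw,\zeta)=(\frac m2+c)f$. Therefore
\[
\nabla^*\nabla f=(\tfrac m4+mc)f+\tfrac m4f-(\tfrac m2+c)f=mf ,
\]
so $f$ lies in a space of dimension $m+1$. If $f=0$, then $w$ belongs to the
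$\frac m2$-eigenspace of $D$, which has real dimension $d$, and is orthogonal
to $\zeta$. Thus $\dim\ker L_\phi\leq\dim\cm$.
\end{proof}

\subsection{A local energy estimate}

We call a bounded linear map $A:X\to L^q$ symmetric if
$\inp{A\psi}{\chi}=\inp{\psi}{A\chi}$ for all $\psi,\chi\in X$.

\begin{Prop}\label{prop:local}
Let $A_n:X\to L^q$ be symmetric, with operator norms tending to $0$. Suppose
that $\psi_n\in X$ satisfy
\[
D\psi_n+A_n\psi_n=N(\psi_n),\qquad 0<\int|\psi_n|^{2^*}\leq\La^m .
\]
Then, along a subsequence, there are $\phi_n\in\cm$ with
$\|\psi_n-\phi_n\|\to0$ and
\begin{equation}\label{necessary}
\inp{A_n\phi_n}{\phi_n}\leq C\|A_n\phi_n\|_q^2 .
\end{equation}
\end{Prop}

\begin{proof}
For large $n$, the equation and \eqref{Hardy} give
$\|\psi_n\|_{2^*}\leq C\|\psi_n\|\leq2C\|\psi_n\|_{2^*}^{2^*-1}$. So $\psi_n$
is bounded in $X$ and bounded away from $0$ in $L^{2^*}$. The hypotheses and
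the conclusion are invariant under translations and dilations, provided we
conjugate $A_n$ accordingly. By (B2) we may therefore assume
$\psi_n\rightharpoonup\phi\neq0$. Rellich's theorem gives $D\phi=N(\phi)$. By
(B1) and weak lower semicontinuity, $\phi\in\cm$ and
$\|\psi_n\|_{2^*}\to\|\phi\|_{2^*}$. Hence $\psi_n\to\phi$ in $L^{2^*}$, and
then in $X$ by the equation.

Let $Z$ be a closed complement of $T_\phi\cm$ in $X$. By the inverse function
theorem, $\psi_n=\phi_n+w_n$ with $\phi_n\in\cm$, $w_n\in Z$, $\phi_n\to\phi$
and $w_n\to0$. The operator $N'(\phi):X\to L^q$ is compact, since it is
multiplication by a bounded matrix function in $L^m$. So
Lemma \ref{lem:nondeg} gives $\|w\|\leq C\|L_\phi w\|_q$ on $Z$. Subtracting the
equations for $\psi_n$ and $\phi_n$, we find
$L_\phi w_n=-A_n\phi_n+o(\|w_n\|)$ in $L^q$. Consequently
\[
\|w_n\|\leq C\|A_n\phi_n\|_q .
\]

The functionals
$\Phi_n(\psi)=\frac12\inp{D\psi+A_n\psi}{\psi}-\frac1{2^*}\int|\psi|^{2^*}$
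have uniformly bounded second derivatives on bounded subsets of $X$. The spinor
$\psi_n$ is a critical point of $\Phi_n$, with
$\Phi_n(\psi_n)=\frac1{2m}\int|\psi_n|^{2^*}$. Taylor's formula at $\psi_n$ gives
\[
\frac{\La^m}{2m}+\frac12\inp{A_n\phi_n}{\phi_n}=\Phi_n(\phi_n)
\leq\Phi_n(\psi_n)+C\|w_n\|^2\leq\frac{\La^m}{2m}+C\|w_n\|^2,
\]
and \eqref{necessary} follows.
\end{proof}

\section{Geometric preliminaries}\label{sec:geo}

\subsection{The Bourguignon-Gauduchon trivialization}

A metric $G$ on an open subset of $\R^m$ is conformal to $e^h$, where $h$ is
the trace-free part of the matrix $\log G$. The volume form of $e^h$ is $dx$.
Following \cite{BG,AGHM}, we trivialize its spinor bundle by the orthonormal
frame $e_i=b_{ij}\pa_j$, where $b=e^{-h/2}$, and we write its Dirac operator as
$D_h=D+A_h$. A primed sum runs over pairwise distinct indices of the Clifford
factors. For a symmetric matrix field $k$, put
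\[
\Theta_k=-\frac1{16}{\sum}'(\pa_ik_{j\bt})\,k_{\bt l}\,\ga_i\ga_j\ga_l .
\]

\begin{Lem}\label{lem:Dirac}
Let $h$ be smooth, symmetric and trace-free, with $|h|\leq1$. Then
\begin{equation}\label{A}
A_h\psi=(b-I)_{ij}\ga_i\pa_j\psi+\tfrac12(\pa_jb_{ij})\ga_i\psi+\Theta\psi,
\qquad\Theta=\Theta_h+O(|h|^2|\pa h|).
\end{equation}
For $U=U_\Psi$ and for every $\phi\in\cm$,
\begin{align}
A_hU&=\tfrac12\rho^{-m}\pa_j\big(\rho^m(b-I)_{ij}\big)\ga_iU
+\tr(b-I)\,\rho^{m/2}\Psi+\Theta U,\label{AU}\\
(A_h\phi,\phi)&=\tfrac1m\tr(b-I)\,|\phi|^{2^*}+(\Theta\phi,\phi).\label{AUU}
\end{align}
Moreover $\tr(b-I)=\frac18|h|^2+O(|h|^3)$.
\end{Lem}

\begin{proof}
In an orthonormal frame the Dirac operator is
$\ga_ie_i+\frac14\inp{\nabla_{e_i}e_j}{e_l}\ga_i\ga_j\ga_l$. The terms of the
second sum with a repeated index add up to
$\frac12(\operatorname{div}e_i)\ga_i=\frac12(\pa_jb_{ij})\ga_i$. The other
terms add up to
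\[
\Theta=\frac18{\sum}'\inp{[e_i,e_j]}{e_l}\ga_i\ga_j\ga_l
=\frac14{\sum}'b_{i\al}(\pa_\al b_{j\bt})(b^{-1})_{\bt l}\,\ga_i\ga_j\ga_l .
\]
Since $b_{jl}$ is symmetric, $b^{-1}$ may be replaced here by
$b^{-1}-I=\frac12h+O(|h|^2)$. This proves \eqref{A}.

By \eqref{dU}, every symmetric matrix $S$ satisfies
$S_{ij}\ga_i\pa_jU=-m\rho S_{ij}x_j\ga_iU+(\tr S)\rho^{m/2}\Psi$. Together with
$\pa_j\rho^m=-2m\rho^{m+1}x_j$, this gives \eqref{AU}. Since $(\ga_iU,U)=0$ and
$(\rho^{m/2}\Psi,U)=\frac1m|U|^{2^*}$, we obtain \eqref{AUU} for $U$, and then
for all bubbles by translation and dilation. The last assertion follows by
expanding the exponential and using $\tr h=0$.
\end{proof}

For $h$ defined on $\R^m$, put $[h]=\sup(|h|+|x||\pa h|)$. If $[h]\leq1$, then
\eqref{A} and \eqref{Hardy} give
\begin{equation}\label{Abound}
\|A_h\psi\|_q\leq C[h]\,\|\psi\| .
\end{equation}
Also $A_h$ is symmetric, because $D_h$ and $D$ are both symmetric with respect
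to $dx$.

By a \emph{chart} for a metric $g$ on $S^m$ we mean an orientation-preserving
diffeomorphism $\Xi:\R^m\to S^m\setminus\{\mathrm{point}\}$. It determines a
field $h$ such that $\Xi^*g$ is conformal to $e^h$. The conformal
identification of spinors preserves \eqref{SY} and the measures
$|\psi|^{2^*}d\vol$ and $|D\psi|^qd\vol$.

If $[h]$ is small, this identification maps $W^{1,q}(S^m)$ into $X$. Indeed,
smooth spinors supported away from the missing point are dense in $W^{1,q}$,
because $q<m$. For such spinors \eqref{Abound} gives
$\|\psi\|\leq2\|D_h\psi\|_q=2\|D_g\psi\|_q$. A solution $\psi\in H^{1/2}$ of
\eqref{SY} has $D_g\psi\in L^q$, so it lies in $W^{1,q}$. It therefore becomes
a solution in $X$ of $D\psi+A_h\psi=N(\psi)$.

For $\xi\in S^m$ and an oriented orthonormal basis $(e_i)$ of $T_\xi S^m$, the
stereographic chart centered at $\xi$ is
\[
\pi(x)=\rho\big((1-|x|^2)\xi+2x_ie_i\big),\qquad \pi^*g_0=4\rho^2I .
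\]
Its Christoffel symbols are $O(\rho|x|)$. Hence, if $\kappa$ is a symmetric
$2$-tensor on $S^m$ and $\pi^*\kappa=4\rho^2S$, then
\begin{equation}\label{stereo}
|S|+(1+|x|)|\pa S|\leq C\|\kappa\|_{C^1}.
\end{equation}
By the conformal covariance of the divergence on trace-free tensors, a
trace-free $\kappa$ is divergence-free if and only if $\pa_j(\rho^mS_{ij})=0$.

\subsection{Expansion of the metric}\label{ss:normal}

Our sign convention is that $R_{ijij}$ is a sectional curvature. For an
algebraic Weyl tensor $W$, define
\[
(k_W)_{ij}=-\tfrac13W_{i\al j\bt}x_\al x_\bt .
\]
The symmetries of $W$ give $\tr k_W=0$, $k_Wx=0$ and $\pa_j(k_W)_{ij}=0$. Hence
\begin{equation}\label{kW}
\pa_j\big(\rho^m(k_W)_{ij}\big)=0 .
\end{equation}
Also $k_W\neq0$ if $W\neq0$, since sectional curvatures determine a curvature
tensor.

We only need conformal normal coordinates to lowest order (cf.\ \cite{LP}). Let
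$G$ be a metric near $0\in\R^m$ with Schouten tensor $P$, and let
$f=\frac12P_{ij}(0)x_ix_j$. The Ricci tensor of $\tilde G=e^{2f}G$ vanishes at
$0$. So its curvature there is the Weyl tensor $W$ of $G$, which we write in
the frame $G(0)^{-1/2}\pa_i$. The normal coordinates
\begin{equation}\label{E}
E(x)=\exp_0^{\tilde G}\big(G(0)^{-1/2}x\big)
\end{equation}
satisfy $E^*\tilde G=I+k_W+O(|x|^3)$. Thus $E^*G$ is conformal to $e^H$, where
$H$ is smooth and trace-free and
\begin{equation}\label{H}
H=k_W+O(|x|^3).
\end{equation}

We now turn to the tensor $\kappa_*$. Write
$\xi=(\xi',\xi'')\in\R^3\oplus\R^{m-2}$. Choose an oriented orthonormal basis
of $T_\xi S^m$ with $e_1,e_2\in\R^3$ and $e_3,\dots,e_{m-1}\in\R^{m-2}$. This
is possible because only orthogonality to $\xi'$, respectively $\xi''$, is
required. We call such a basis \emph{adapted}. For $1\leq i\leq m-1$, the
reflection $R_i$ in $e_i^\perp$ fixes $\xi$ and preserves $u$. In the
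corresponding chart $\pi$ it is the map $x_i\mapsto-x_i$.

\begin{Lem}\label{lem:Weyl}
Let $\dot W=\frac d{dt}\big|_{t=0}W(g_0+t\kappa_*)$. For every $\xi\in S^m$,
the tensor $\dot W(\xi)$ is non-zero and invariant under $R_1,\dots,R_{m-1}$.
\end{Lem}

\begin{proof}
The invariance holds because the $R_i$ are isometries of $g_0+t\kappa_*$. For
$t>0$ this metric is induced on the graph of $\sqrt t\,u$ in $S^m\times\R$. For
$i,j\leq4$ we have $du(e_i)=0$ and $\nabla^2u(e_i,e_j)=a_i\delta_{ij}$, where
$a_1=a_2=2-2u$ and $a_3=a_4=-2u$. By the Gauss equation, the sectional
curvatures of the planes $e_i\wedge e_j$ are
$K_{ij}=1+ta_ia_j/(1+t|du|^2)$. The Schouten tensor contributes $P_{ii}+P_{jj}$
to $K_{ij}$, so it cancels in the following combination:
\[
W_{1212}+W_{3434}-W_{1313}-W_{2424}=K_{12}+K_{34}-K_{13}-K_{24}
=\frac{4t}{1+t|du|^2}.
\]
The derivative at $t=0$ is $4$.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

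\subsection{Some estimates}

Consider smooth, symmetric, trace-free fields $h_n$ on $\R^m$ with
$|h_n|\leq1$, and positive numbers $s_n\to0$, such that
\begin{equation}\label{hyp}
\begin{gathered}
|h_n|+(1+|x|)|\pa h_n|\leq Cs_n(1+|x|)^2,\\
h_n/s_n\to k\ \text{ in }C^1_{loc},\qquad\pa_j(\rho^mk_{ij})=0 .
\end{gathered}
\end{equation}
Define
\[
Q(k,\Psi)=\frac{|\Psi|^2}8\int\rho^m|k|^2dx+(K\Psi,\Psi),\qquad
K=\int\rho^m(1+x)\Theta_k(1-x)\,dx .
\]
The integrands are $O((1+|x|)^{5-2m})$, so the integrals converge for $m\geq6$.

\begin{Lem}\label{lem:expansion}
Assume \eqref{hyp}, and let $\phi_n=\phi_{y_n,\lambda_n,\Psi_n}$ with
$(y_n,\lambda_n,\Psi_n)\to(0,1,\Psi)$. Then
\[
\|A_{h_n}\phi_n\|_q=o(s_n),\qquad
s_n^{-2}(A_{h_n}\phi_n,\phi_n)\to\tfrac18|\Psi|^2\rho^m|k|^2+(\Theta_kU_\Psi,U_\Psi)
\ \text{ in }L^1 .
\]
In particular $\inp{A_{h_n}\phi_n}{\phi_n}=s_n^2Q(k,\Psi)+o(s_n^2)$.
\end{Lem}

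\begin{proof}
We have $|\phi_n|+(1+|x|)|\pa\phi_n|\leq C(1+|x|)^{1-m}$. So \eqref{A} and
\eqref{AUU} give
\[
|A_{h_n}\phi_n|\leq Cs_n(1+|x|)^{2-m},\qquad
|(A_{h_n}\phi_n,\phi_n)|\leq Cs_n^2(1+|x|)^{5-2m}.
\]
Since $m>5$, we have $(1+|x|)^{2-m}\in L^q$ and $(1+|x|)^{5-2m}\in L^1$. By
\eqref{A} and the computation leading to \eqref{AU}, the pointwise limit of
$s_n^{-1}A_{h_n}\phi_n$ is
$-\frac14\rho^{-m}\pa_j(\rho^mk_{ij})\ga_iU_\Psi=0$. The pointwise limit of
$s_n^{-2}(A_{h_n}\phi_n,\phi_n)$ is read off from \eqref{AUU}. Dominated
convergence finishes the proof, since the adjoint of $1-x$ is $1+x$.
\end{proof}

We regard $K$ as an element of the real Clifford algebra, identified with the
exterior algebra of $\R^m$. Since $\Theta_k$ is a $3$-form,
\begin{equation}\label{degrees}
(1+x)\Theta_k(1-x)=(\Theta_k-x\Theta_kx)+2\,x\wedge\Theta_k
\end{equation}
is the sum of a $3$-form and a $4$-form.

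\begin{Lem}\label{lem:sym}
Let $k$ be as in \eqref{hyp}. Suppose that $k\neq0$ and that $k$ is invariant
under the reflections $R_i:x_i\mapsto-x_i$ for $1\leq i\leq m-1$, that is,
$k(R_ix)=R_ik(x)R_i$. Then $Q(k,\Psi)>0$ for every $\Psi\neq0$.
\end{Lem}

\begin{proof}
The construction of $K$ from $k$ is $O(m)$-equivariant, so $K$ is invariant
under $R_1,\dots,R_{m-1}$. Every basic form of degree $3$ or $4$ contains an
index $i\leq m-1$, and it changes sign under that $R_i$. Hence $K=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $g_n=g_0+t_n\kappa_n$, where $0<t_n\to0$ and $\kappa_n\to\kappa_*$ in
$C^\infty$. It suffices to prove (1) and (2) for $g_n$ with $n$ large, and to
deduce (3) from (2). Since $W(g_0)=0$, we have
\begin{equation}\label{Wn}
t_n^{-1}W(g_n)\to\dot W\quad\text{uniformly on }S^m,
\end{equation}
and (1) follows from Lemma \ref{lem:Weyl}.

Suppose that (2) fails along a subsequence. Then \eqref{SY} for $g_n$ has
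solutions $\psi_n$ such that the measures $\mu_n=|\psi_n|^{2^*}d\vol_{g_n}$
have mass in $(0,\La^m]$. We pass to further subsequences without comment.

\medskip
\noindent\emph{Step 1. Locating the bubble.}
In a fixed stereographic chart, the field associated with $g_n$ has
$[h]=O(t_n)$ by \eqref{stereo}. By \eqref{Abound} and
Proposition \ref{prop:local}, the distance in total variation from $\mu_n$ to
the measure of some bubble tends to $0$. On $S^m$, the measure of a bubble is
the image of $(m/2)^md\vol_{g_0}$ under a M\"obius transformation. Every such
transformation is a product of a rotation, a stereographic dilation and a
rotation. So this measure is $\nu_{0,\vr_n}$, with $0<\vr_n\leq1$, in a
stereographic chart centered at some point $\xi_n$.

We may assume $\xi_n\to\xi$ and $\vr_n\to\vr\in[0,1]$. Pulling back by
rotations that tend to the identity preserves the condition
$\kappa_n\to\kappa_*$, so we may even assume $\xi_n=\xi$. Let $\pi$ be the
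chart defined by an adapted basis at $\xi$. Then
\begin{equation}\label{TV}
\mu_n-\pi_*\nu_{0,\vr_n}\to0\quad\text{in total variation.}
\end{equation}

\medskip
\noindent\emph{Step 2. Choice of coordinates.}
We construct charts $\Xi_n$ for $g_n$, with associated fields $h_n$, such that:
\begin{itemize}
\item[(a)] $[h_n]\to0$, and \eqref{hyp} holds with a limit $k\neq0$ that is
invariant under $R_1,\dots,R_{m-1}$;
\item[(b)] $\vr_n^{-1}\pi^{-1}\circ\Xi_n\to\id$ in $C^1$ on every compact
subset of $\R^m$.
\end{itemize}

\emph{The case $\vr>0$.}
Put $\Xi(x)=\pi(\vr x)$, and let $\hat g=e^{2f}g_0$ be the round metric on
$S^m$ with $\Xi^*\hat g=4\rho^2I$. By the transverse-traceless decomposition
\cite[Lemma 4.57]{Besse}, there are a smooth vector field $Y$ and a smooth
function $v$ such that
\[
e^{2f}\kappa_*=\hat k+\mathcal L_Y\hat g+v\hat g,
\]
where $\hat k$ is trace-free and divergence-free for $\hat g$. The tensor
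$\hat k$ is unique. The reflections $R_i$ preserve $\hat g$ and
$e^{2f}\kappa_*$, so they preserve $\hat k$. Let $F_n$ be the flow of $Y$ at
time $-t_n$. Then
\[
F_n^*(e^{2f}g_n)=\hat g+t_n(\hat k+v\hat g)+o(t_n)\quad\text{in }C^\infty .
\]
If $\hat k$ were zero, then $F_n^*g_n$ would be conformal to $\hat g+o(t_n)$,
and its Weyl tensor would be $o(t_n)$. This contradicts \eqref{Wn}, so
$\hat k\neq0$.

Take $\Xi_n=F_n\circ\Xi$ and $s_n=t_n$, and define $k$ by
$\Xi^*\hat k=4\rho^2k$. The estimate \eqref{stereo}, applied to $\hat g$ and
$\Xi$, gives $|h_n|+(1+|x|)|\pa h_n|\leq Ct_n$ and $h_n/t_n\to k$ in
$C^1_{loc}$. Since $\hat k$ is divergence-free, $\pa_j(\rho^mk_{ij})=0$. Thus
(a) holds, and (b) follows from $F_n\to\id$ and $\vr_n\to\vr$.

\smallskip
\emph{The case $\vr=0$.}
Write $\pi^*g_n=4\rho^2G_n$. Then $G_n=I+O(t_n)$ in $C^\infty_{loc}$. Let $E_n$
be the map \eqref{E} for $G_n$. Smooth dependence of geodesics on the metric
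gives $E_n=\id+O(t_n)$ in $C^\infty(\overline{B_2})$. Choose
$\eta\in C_c^\infty(B_2)$ with $\eta=1$ on $B_1$. For large $n$, the map
$F_n=\id+\eta\,(E_n-\id)$ is a diffeomorphism of $\R^m$ that fixes $0$ and is
the identity outside $B_2$.

Let $H_n$ be the trace-free part of $\log F_n^*G_n$. By \eqref{stereo} we have
$[H_n]\leq Ct_n$, and also $\|H_n\|_{C^3(B_1)}\leq Ct_n$. By \eqref{H} and
Taylor's formula,
\[
|H_n-k_{W_n}|+|x|\,|\pa(H_n-k_{W_n})|\leq Ct_n|x|^3\quad\text{on }B_1,
\]
where $W_n$ is the Weyl tensor of $G_n$ at $0$. By \eqref{Wn}, $W_n/t_n$
converges to a non-zero multiple $W_\infty$ of $\dot W(\xi)$. In particular
$|H_n|\leq Ct_n|x|^2$ and $|\pa H_n|\leq Ct_n|x|$ on $B_1$. These two bounds
extend to $\R^m$ because $[H_n]\leq Ct_n$.

Take $\Xi_n(x)=\pi(F_n(\vr_nx))$ and $s_n=t_n\vr_n^2$. Then
$h_n(x)=H_n(\vr_nx)$, so $[h_n]=[H_n]\to0$. The estimates above and \eqref{kW}
give \eqref{hyp} with $k=k_{W_\infty}$. By Lemma \ref{lem:Weyl}, this $k$ is
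non-zero and invariant. Finally, (b) holds because $F_n(0)=0$ and $dF_n\to I$
uniformly.

\medskip
\noindent\emph{Step 3. The contradiction.}
By (b), the densities of the measures $\Xi_n^*\pi_*\nu_{0,\vr_n}$ converge
pointwise to the density of $\nu_{0,1}$. All these measures have mass $\La^m$,
so they converge in total variation by Scheff\'e's lemma. With \eqref{TV}, this
gives $\Xi_n^*\mu_n\to\nu_{0,1}$ in total variation.

Now apply Proposition \ref{prop:local} in the charts $\Xi_n$, with
$A_n=A_{h_n}$. We obtain bubbles $\phi_n=\phi_{y_n,\lambda_n,\Psi_n}$ that
satisfy \eqref{necessary} and $\|\psi_n-\phi_n\|_{2^*}\to0$. Hence
$\nu_{y_n,\lambda_n}\to\nu_{0,1}$ in total variation, which forces
$(y_n,\lambda_n)\to(0,1)$. We may assume $\Psi_n\to\Psi$. By
Lemma \ref{lem:expansion}, inequality \eqref{necessary} becomes
\[
s_n^2\,Q(k,\Psi)\leq o(s_n^2).
\]
But $Q(k,\Psi)>0$ by (a) and Lemma \ref{lem:sym}. This contradiction proves (2).

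\medskip
\noindent\emph{Step 4. Proof of {\rm(3)}.}
By (2) and (A3), the inequality $\lmin<\La$ is impossible. So $\lmin=\La$ by
(A1). Suppose that $\tilde g\in[g]$ attains this value, and let $\psi$ be an
eigenspinor for $\lambda_1^+(\tilde g)$. By (A2) and H\"older's inequality,
\[
\La\leq J(\psi)\leq\lambda_1^+(\tilde g)\Vol(S^m,\tilde g)^{1/m}=\La .
\]
Equality in H\"older's inequality means that $|\psi|$ is constant. A multiple
of $\psi$ then solves \eqref{SY} for $\tilde g$, with
$\int|\psi|^{2^*}d\vol_{\tilde g}=\La^m$. By conformal covariance this
contradicts (2). \qed

\subsection{Proof of Theorem \ref{positive}}

\begin{Lem}\label{lem:Q}
Let $c_m=\frac1{m(m+2)}\int|x|^4\rho^mdx$. For every algebraic Weyl tensor $W$,
\[
Q(k_W,\Psi)=\frac{c_m}{32}
\Big(\sum_{\al,\bt}|\mathcal W_{\al\bt}\Psi|^2-\frac43|W|^2|\Psi|^2\Big).
\]
\end{Lem}

\begin{proof}
Write $k=k_W$, and let $\langle\cdot\rangle_S$ denote the mean over the unit
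sphere. We use
\[
\langle x_ix_jx_\al x_\bt\rangle_S
=\frac{\delta_{ij}\delta_{\al\bt}+\delta_{i\al}\delta_{j\bt}+\delta_{i\bt}\delta_{j\al}}{m(m+2)} .
\]
The Bianchi identity gives $W_{i\al j\bt}W_{i\bt j\al}=\frac12|W|^2$. Hence
$\langle|k|^2\rangle_S=\frac{|W|^2}{6m(m+2)}$, and the first term of $Q$ is
$\frac{c_m}{48}|W|^2|\Psi|^2$.

The $3$-form in \eqref{degrees} is odd in $x$, so only $2x\wedge\Theta_k$
contributes to $K$. For a homogeneous cubic polynomial $p$, the divergence
theorem gives $\langle x_ap\rangle_S=\frac1{m+2}\langle\pa_ap\rangle_S$. The
Bianchi identity gives $\pa_ik_{j\bt}-\pa_jk_{i\bt}=W_{ij\bt\al}x_\al$. The
second derivatives $\pa_a\pa_ik$ cancel by antisymmetry, and we obtain
\[
\langle2x\wedge\Theta_k\rangle_S
=-\frac1{8(m+2)}{\sum}'\langle\pa_ik_{j\bt}\,\pa_ak_{l\bt}\rangle_S\,\ga_i\ga_j\ga_a\ga_l
=-\frac{\mathcal P}{32m(m+2)},
\]
where $\mathcal P={\sum}'W_{ij\al\bt}W_{al\al\bt}\,\ga_i\ga_j\ga_a\ga_l$. Thus
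$K=-\frac{c_m}{32}\mathcal P$. Finally,
$\sum_{\al,\bt}\mathcal W_{\al\bt}^2=\mathcal P-2|W|^2$, and each
$\mathcal W_{\al\bt}$ is skew-Hermitian. So
$(\mathcal P\Psi,\Psi)=2|W|^2|\Psi|^2-\sum_{\al,\bt}|\mathcal W_{\al\bt}\Psi|^2$,
and the formula follows.
\end{proof}

Normalize the spinor in \eqref{criterion} by $|\Psi|=m^{(m-1)/2}$. Put
$U=U_\Psi$, $k=k_{W(p)}$ and $Q=Q(k,\Psi)$. By Lemma \ref{lem:Q}, $Q<0$.

By Subsection \ref{ss:normal}, there are coordinates on a small ball
$B_{2\delta}$ centered at $p$ in which $g$ is conformal to $e^H$, with $H$ as
in \eqref{H}. Extend $H$ to a compactly supported trace-free field with
$|H|\leq1$. Then $h(x)=H(\vr x)$ satisfies \eqref{hyp} as $\vr\to0$, with
$s=\vr^2$.

Choose $\eta\in C_c^\infty(B_{2\delta})$ with $0\leq\eta\leq1$ and $\eta=1$ on
$B_\delta$. Put $\eta_\vr(x)=\eta(\vr x)$ and $\varphi=\eta_\vr U$. This
defines a smooth spinor on $M$. By conformal invariance, $J(\varphi)$ may be
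computed with $D_h$ and $dx$. We have $D_h\varphi=DU+r$, where
\[
r=\eta_\vr A_hU+(\eta_\vr-1)DU+b_{ij}(\pa_j\eta_\vr)\ga_iU .
\]
The last term is pointwise orthogonal to $U$, and
$\int_{|x|>\delta/\vr}|U|^{2^*}=O(\vr^m)$. So Lemma \ref{lem:expansion} gives
\begin{equation}\label{pairings}
\inp rU=\vr^4Q+o(\vr^4),\qquad
\inp{D_h\varphi}{\varphi}=\La^m+\vr^4Q+o(\vr^4).
\end{equation}

By \eqref{kW}, the term of order $\vr^2$ in \eqref{AU} vanishes. Therefore
$|r|\leq C\vr^3(1+|x|)^{3-m}$ for $|x|\leq2\delta/\vr$. Outside this ball,
$|r|=|DU|\leq C|x|^{-m-1}$. Integration gives $\int|r|^q=O(\vr^{30/7})$ if
$m=6$, and $\int|r|^q=O(\vr^{3q}|\ln\vr|)$ with $3q>5$ if $m\geq7$. In both
cases $\int|r|^q=o(\vr^4)$.

For $1<q<2$ we have the elementary inequality
$|v+w|^q\leq|v|^q+q|v|^{q-2}(v,w)+C|w|^q$. We apply it with $v=DU$ and $w=r$.
Since $|DU|^{q-2}DU=U$ and $\int|DU|^q=\La^m$, it gives
\[
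\int|D_h\varphi|^q\leq\La^m+q\,\vr^4Q+o(\vr^4).
\]
Together with \eqref{pairings}, this yields
\[
J(\varphi)\leq\La+\La^{1-m}Q\,\vr^4+o(\vr^4)<\La
\]
for small $\vr$. The theorem now follows from (A1)--(A3). \qed

\begin{thebibliography}{99}

\bibitem{Am03} B. Ammann, \emph{A variational problem in conformal spin
geometry}, Habilitationsschrift, Universit\"at Hamburg, 2003.

\bibitem{Am09} B. Ammann, The smallest Dirac eigenvalue in a spin-conformal
class and cmc immersions, \emph{Comm. Anal. Geom.} 17 (2009), 429--479.

\bibitem{AGHM} B. Ammann, J.-F. Grosjean, E. Humbert, B. Morel, A spinorial
analogue of Aubin's inequality, \emph{Math. Z.} 260 (2008), 127--151.

\bibitem{AHM} B. Ammann, E. Humbert, B. Morel, Mass endomorphism and spinorial
Yamabe type problems on conformally flat manifolds, \emph{Comm. Anal. Geom.} 14
(2006), 163--182.

\bibitem{Aubin} T. Aubin, \'Equations diff\'erentielles non lin\'eaires et
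probl\`eme de Yamabe concernant la courbure scalaire, \emph{J. Math. Pures
Appl.} 55 (1976), 269--296.

\bibitem{Bar} C. B\"ar, Lower eigenvalue estimates for Dirac operators,
\emph{Math. Ann.} 293 (1992), 39--46.

\bibitem{Besse} A. L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem{BMW} W. Borrelli, A. Malchiodi, R. Wu, Ground state Dirac bubbles and
Killing spinors, \emph{Comm. Math. Phys.} 383 (2021), 1151--1180.

\bibitem{BG} J.-P. Bourguignon, P. Gauduchon, Spineurs, op\'erateurs de Dirac
et variations de m\'etriques, \emph{Comm. Math. Phys.} 144 (1992), 581--599.

\bibitem{Brendle} S. Brendle, Blow-up phenomena for the Yamabe equation,
\emph{J. Amer. Math. Soc.} 21 (2008), 951--979.

\bibitem{CMY} J.-H. Cheng, A. Malchiodi, P. Yang, On the Sobolev quotient of
three-dimensional CR manifolds, arXiv:1904.04665.

\bibitem{Hijazi} O. Hijazi, A conformal lower bound for the smallest eigenvalue
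of the Dirac operator and Killing spinors, \emph{Comm. Math. Phys.} 104 (1986),
151--162.

\bibitem{Is11} T. Isobe, Nonlinear Dirac equations with critical nonlinearities
on compact spin manifolds, \emph{J. Funct. Anal.} 260 (2011), 253--307.

\bibitem{Is13} T. Isobe, A perturbation method for spinorial Yamabe type
equations on $S^m$ and its application, \emph{Math. Ann.} 355 (2013),
1255--1299.

\bibitem{IX} T. Isobe, T. Xu, Solutions of spinorial Yamabe-type problems on
$S^m$: perturbations and applications, \emph{Trans. Amer. Math. Soc.} 376 (2023).

\bibitem{LP} J. M. Lee, T. H. Parker, The Yamabe problem, \emph{Bull. Amer.
Math. Soc.} 17 (1987), 37--91.

\bibitem{Lott} J. Lott, Eigenvalue bounds for the Dirac operator,
\emph{Pacific J. Math.} 125 (1986), 117--126.

\bibitem{PV} B. Premoselli, J. V\'etois, Nonexistence of minimizers for the
second conformal eigenvalue near the round sphere in low dimensions,
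arXiv:2408.07823.

\bibitem{SX} Y. Sire, T. Xu, On the B\"ar-Hijazi-Lott invariant for the Dirac
operator and a spinorial proof of the Yamabe problem, arXiv:2112.03640.

\bibitem{Solimini} S. Solimini, A note on compactness-type properties with
respect to Lorentz norms of bounded subsets of a Sobolev space, \emph{Ann.
Inst. H. Poincar\'e Anal. Non Lin\'eaire} 12 (1995), 319--337.

\bibitem{WZ} G. Wang, M. Zhang, Stability of spinorial Sobolev inequalities on
$\mathbb S^n$, arXiv:2508.09047.

\bibitem{WX} J. Wei, T. Xu, Noncompactness and a sharp dimension threshold for
the spinorial Yamabe equation, arXiv:2611.38828.

\end{thebibliography}

\end{document}
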